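\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title[Counterexamples that persist under time changes]{Counterexamples to the Katok--Spatzier conjecture that persist under time changes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ad}{\operatorname{Ad}}

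\begin{document}

\begin{abstract}
We show that the Katok--Spatzier conjecture is false even up to time change. We construct real-analytic transitive Anosov actions of $\R^k$ such that no time change of a finite cover has a rank one factor, is algebraic, or is totally Anosov. Their periodic orbits are nowhere dense. The examples are products twisted by a cocycle with values in a solvable group.

The same construction gives counterexamples to the original conjecture for every higher rank group $\R^m\times\Z^l$ with $m\geq1$. It also gives a non-algebraic Anosov action of a semisimple Lie group whose simple factors all have real rank at least two.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a closed connected manifold and actions of $\R^k$ on $M$ are locally free, with orbit foliation $\cO$. An element $a$ of a $C^1$ action $\alpha$ is \emph{Anosov} if there is a continuous $\alpha$-invariant splitting
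\[
TM=E^s_a\oplus T\cO\oplus E^u_a
\]
such that $D\alpha(ta)$ contracts $E^s_a$ and $D\alpha(-ta)$ contracts $E^u_a$, uniformly and exponentially, as $t\to+\infty$. The action is \emph{Anosov} if such an element exists, \emph{totally Anosov} if such elements are dense, and \emph{transitive} if some orbit is dense. It is \emph{algebraic} if it acts by affine maps on a space $K\backslash G/\Lambda$, where $G$ is a Lie group, $K$ a compact subgroup and $\Lambda$ a cocompact lattice. The same terms are used for actions of $\R^m\times\Z^l$.

The Katok--Spatzier conjecture, as recorded in \cite[Conjecture 1.4]{V}, says that a transitive $C^\infty$ Anosov action without rank one factors is, up to a finite cover, smoothly conjugate to an algebraic action. Rodriguez Hertz and Wang \cite{RHW} proved such a conjugacy for $\Z^l$-actions on infranilmanifolds whose linearization has no rank one factor. Spatzier and Vinhage \cite{SV} proved it for cone transitive, totally Cartan actions.

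Vinhage \cite{V} disproved the conjecture by reparametrizing a product of two Anosov flows, each flow by a cocycle over the other. Maldonado and Son \cite{MS} extended his examples. They also showed that every H\"older cocycle over a product of transitive Anosov flows is cohomologous to a sum of cocycles over the factors, and they computed how a time change moves the Lyapunov functionals of periodic orbits. In all these examples the rank one factors reappear when the time change is undone.

Two repairs of the conjecture have therefore been put forward. One is to assume that the action is totally Anosov \cite{SV}. The other is to work up to time change. Spatzier \cite[\S2.4, Comment C]{Sp} suggests that all Anosov actions which are not totally Anosov may come from time changes, and Lee and Maldonado \cite[footnote 1]{LM} propose to ask only for algebraicity up to time change. If time changes are allowed in both the hypothesis and the conclusion, the second repair takes the following weak form.

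\begin{conjecture}[Katok--Spatzier up to time change]\label{conj}
Let $\alpha\colon\R^k\curvearrowright M$ be a transitive $C^\infty$ Anosov action. If no time change of a finite cover of $\alpha$ has a rank one factor, then some time change of a finite cover of $\alpha$ is conjugate to an algebraic action.
\end{conjecture}

We disprove this statement.

\subsection{Main results}

A \emph{cocycle} over $\alpha$ is a continuous map $(b,x)\mapsto\varphi_x(b)$ from $\R^k\times M$ to a vector space such that $\varphi_x(b+b')=\varphi_x(b)+\varphi_{\alpha(b)x}(b')$. Suppose that $\varphi$ is $\R^k$-valued and $C^r$, and that every $\varphi_x$ has a $C^r$ inverse. Then
\begin{equation}\label{eq:timechange}
\beta(\varphi_x(b))x=\alpha(b)x
\end{equation}
defines an action $\beta$, called a \emph{$C^r$ time change} of $\alpha$; see \cite[\S2]{MS}. Up to topological conjugacy, the $C^0$ time changes of $\alpha$ are exactly the actions orbit equivalent to $\alpha$. Finite covers are always connected and carry the lifted action.

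\begin{definition}
A \emph{flow factor} of $\alpha$ consists of a continuous flow $f$ on a compact metric space $Y$, a nonzero linear map $\sigma\colon\R^k\to\R$ and a continuous surjection $\pi\colon M\to Y$ such that $\pi(\alpha(b)x)=f^{\sigma(b)}\pi(x)$. It is \emph{trivial} if $Y$ is a point, and \emph{nonsingular} if $f$ has no fixed point. It is \emph{smooth} if $Y$ is a closed manifold, $f$ is $C^1$ and $\pi$ is a $C^1$ submersion.
\end{definition}

A \emph{rank one factor} in the sense of \cite{V} is a flow factor which is both nonsingular and smooth. The definition in \cite{SV} also allows locally free actions of compact extensions of $\R$. Dividing by the compact group turns such a factor into a nonsingular flow factor. Our first result excludes all of these.

\begin{mainthm}\label{thm:main}
For every even $k\geq6$ there is a real-analytic Anosov action $\alpha$ of $\R^k$ on a closed manifold such that $\alpha$, and each of its finite covers, has the following properties.
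\begin{enumerate}
\item It is transitive, and all its flow factors are trivial.
\item No $C^0$ time change has a nonsingular flow factor, and no $C^1$ time change has a nontrivial smooth flow factor.
\item No $C^0$ time change is topologically conjugate to an algebraic action, and no $C^1$ time change is totally Anosov.
\item Its periodic orbits are nowhere dense.
\end{enumerate}
In particular, Conjecture~\ref{conj} is false.
\end{mainthm}

\begin{maincor}\label{cor:open}
Every $C^\infty$ action sufficiently $C^1$ close to $\alpha$ is also a counterexample to Conjecture~\ref{conj}.
\end{maincor}

As in \cite{V,MS}, one factor of a product drives the other through a cocycle, so that the Lyapunov functionals vary from one periodic orbit to another while some Anosov elements survive. Here the cocycle takes values in a solvable group instead of the acting group. We drive an algebraic Anosov action by the Iwasawa cocycle over north--south flows on projective lines. The Lyapunov functionals over two opposite poles then differ by a reflection, and no time change can undo a reflection. This action still has flow factors onto a closed interval, with fixed endpoints. A time change of the kind used in \cite{V,MS} removes them.

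The ingredients are classical. Induction from a parabolic subgroup is a standard source of actions without invariant measures \cite{St,NZ}. In the simplest case the induced flow is the geodesic flow of a foliation by hyperbolic planes, as studied in \cite{BGM}. The algebraic actions we start from are suspensions and twisted Weyl chamber flows, as in \cite{KS}. What we add is that the induced action, together with a commuting group, can be Anosov on the whole manifold.

Theorem~\ref{thm:main} leaves untouched the conjecture for totally Anosov actions and the conjecture for $\Z^l$-actions. By (4), it also leaves untouched the versions of Conjecture~\ref{conj} that assume an invariant volume or \emph{cone transitivity}, that is, a dense orbit under a cone of Anosov elements. Spatzier and Vinhage assume cone transitivity in order to obtain dense periodic orbits \cite[\S2.1]{SV}. Property (4) shows that, for general Anosov actions, transitivity does not suffice.

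\subsection{Applications to Cartan actions and semisimple groups}

An Anosov action is \emph{Cartan} if the minimal nonzero intersections of stable bundles of Anosov elements, called the coarse Lyapunov bundles, are line bundles. For $\R^m\times\Z^l$-actions, a rank one factor may also be a diffeomorphism of a manifold of positive dimension. The homomorphism $\sigma$ must be onto $\R$ or $\Z$, and one may first pass to a finite cover and a subgroup of finite index \cite{V}.

It is observed after \cite[Conjecture 1.7]{SV} that Vinhage's construction needs $m\geq2$, and that the original conjecture might hold for $m\leq1$. Damjanovi\'c and Zhang \cite{DZ} have shown that, for $m=0$, perturbing a product of two Anosov diffeomorphisms cannot destroy its factors. We settle the case $m=1$, already in dimension five.

\begin{mainthm}\label{thm:cartan}
Let $m\geq1$, $l\geq0$ and $k=m+l\geq2$. There is a transitive real-analytic Cartan action of $\R^m\times\Z^l$ on a closed manifold of dimension $k+m+2$, with real-analytic coarse Lyapunov bundles, which has no $C^1$ rank one factor and no finite cover topologically conjugate to an algebraic action.

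Its suspension to an $\R^k$-action satisfies (3) and (4) of Theorem~\ref{thm:main}. Every smooth flow factor of a $C^1$ time change of a finite cover of the suspension is a point or a circle.
\end{mainthm}

Call an action of a split semisimple Lie group \emph{Anosov} if its restriction to a split Cartan subgroup is Anosov. When all simple factors have real rank at least two, Damjanovi\'c, Spatzier, Vinhage and Xu \cite{DSVX} proved that volume preserving totally Anosov actions are algebraic up to a finite cover, extending work of Goetze and Spatzier \cite{GS}. For volume preserving actions of lattices in higher rank simple groups, one Anosov diffeomorphism is enough \cite{LM}. For connected groups, the Anosov property alone does not give rigidity.

\begin{mainthm}\label{thm:semisimple}
The group $\SL_3(\R)\times\SL_6(\R)\times\SL_6(\R)$ has a locally free real-analytic Anosov action on a closed manifold with a dense orbit and no invariant probability measure. In particular, no finite cover of this action is topologically conjugate to an algebraic action.
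\end{mainthm}

Finally, the suggestion in \cite{Sp} fails even for conservative actions.

\begin{mainthm}\label{thm:volume}
There is an ergodic volume preserving $C^\infty$ Anosov action of $\R^2$ on a closed $7$-manifold none of whose $C^1$ time changes is totally Anosov.
\end{mainthm}

\subsection{Structure of paper}

Section~\ref{sec:cocycles} collects facts about time changes, including the orientation obstruction of Lemma~\ref{lem:orientation}. Section~\ref{sec:twist} constructs the twisted products and proves that they are Anosov. Section~\ref{sec:factors} studies the flow factors of their time changes. Theorem~\ref{thm:main} and Corollary~\ref{cor:open} are proved in Section~\ref{sec:main}, and the other three theorems in Section~\ref{sec:applications}.

\section{Cocycles}\label{sec:cocycles}

Let $\beta$ be a $C^0$ time change of $\alpha$, with cocycle $\varphi$ as in \eqref{eq:timechange}. The maps $\varphi_x^{-1}$ form a cocycle over $\beta$, and being a $C^r$ time change is an equivalence relation. A cocycle over a compact space grows at most linearly. Applying this to $\varphi$ and to its inverse, we find $C$ such that
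\begin{equation}\label{eq:linear}
C^{-1}|b|-C\leq|\varphi_x(b)|\leq C|b|+C\qquad\text{for all }b\text{ and }x.
\end{equation}

\subsection{Period maps}

For an invariant probability measure $\mu$, put $\cP_\mu(b)=\int\varphi_x(b)\,d\mu(x)$. This map is linear. A point $p$ is \emph{periodic} if its orbit is compact. As in \cite{MS}, we write $\cP_p$ when $\mu$ is the invariant measure on that orbit.

\begin{lemma}\label{lem:period}
If $\mu$ is ergodic, then $\cP_\mu$ is invertible and $\varphi_x(b)=\cP_\mu(b)+o(|b|)$ for $\mu$-almost every $x$. If $p$ is periodic, then $\varphi_p-\cP_p$ is bounded, and the sign of $\det\cP_p$ does not depend on $p$.
\end{lemma}

\begin{proof}
For $b\in\Q^k$, the limit of $\varphi_x(nb)/n$ exists almost everywhere by Birkhoff's theorem. The cocycle identity shows that it is $\alpha$-invariant, so it equals $\cP_\mu(b)$. The same identity and \eqref{eq:linear} give $|\varphi_x(b)-\varphi_x(b')|\leq C|b-b'|+C$. Convergence in rational directions therefore implies the stated asymptotics. The lower bound in \eqref{eq:linear} then shows that $\cP_\mu$ is injective.

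For periodic $p$, the map $\varphi_p-\cP_p$ is invariant under translation by the stabilizer of $p$, which is a lattice. It is thus bounded, and $\varphi_p$ is properly homotopic to $\cP_p$. So $\det\cP_p>0$ exactly when $\varphi_p$ preserves orientation. Since $M$ is connected, either all the homeomorphisms $\varphi_x$ preserve orientation or none does.
\end{proof}

\subsection{$C^1$ time changes}

Now let $\alpha$ and the time change be $C^1$, and let $\cN=TM/T\cO$. When we differentiate $\beta(c)x=\alpha(\varphi_x^{-1}(c))x$ in $x$, the term coming from $\varphi^{-1}$ is tangent to $\cO$. Hence
\begin{equation}\label{eq:normal}
D_x\beta(c)=D_x\alpha(b)\quad\text{on }\cN_x,\qquad\text{where }b=\varphi_x^{-1}(c).
\end{equation}

\begin{lemma}\label{lem:persist}
Let $a$ be Anosov for $\alpha$. If $\sup_{b,x}\|D_b\varphi_x-I\|$ is small enough, then $a$ is Anosov for $\beta$.
\end{lemma}

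\begin{proof}
The hyperbolicity estimates for $\alpha(ta)$ hold, with the same splitting and uniform constants, for all elements of a small ball $B$ around $a$. The hypothesis gives $\varphi_x^{-1}(ta)\in tB$, so $\beta(ta)$ is hyperbolic on $\cN$ by \eqref{eq:normal}. On the $\beta$-invariant bundle $T\cO\oplus E_a^s$, it preserves a frame of $T\cO$ and contracts the quotient exponentially. The graph transform then gives a continuous contracted complement to $T\cO$. This complement consists of the vectors that tend to zero, so it is invariant under all of $\beta$. The unstable bundle is obtained in the same way.
\end{proof}

By \cite[Lemma 6.4]{MS}, a time change transforms the Lyapunov functionals at $p$ by the period map. Combining that observation with Lemma~\ref{lem:period} gives an obstruction. We write $\asymp$ for equality up to bounded positive factors.

\begin{lemma}\label{lem:orientation}
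Let $\alpha$ be transitive and let $p,q$ be periodic. Let $F_1,\dots,F_k$ be nonzero continuous invariant subbundles of $\cN$, each with a continuous invariant complement. Suppose that there are linear functionals $\lambda^j_p,\lambda^j_q$ with
\[
\|D\alpha(b)v\|\asymp e^{\lambda^j_x(b)}\|v\|\qquad\text{for }x\in\{p,q\},\ v\in F_j(x),\ b\in\R^k.
\]
If $(\lambda_p^j)_j$ and $(\lambda_q^j)_j$ are oppositely oriented bases of $(\R^k)^*$, then no $C^1$ time change of $\alpha$ is totally Anosov.
\end{lemma}

\begin{proof}
Let $c$ be Anosov for a $C^1$ time change $\beta$. Let $\Pi_c$ be the projection of $\cN$ onto its unstable part along its stable part, and let $\Pi_j$ be a continuous invariant projection onto $F_j$. By \eqref{eq:normal}, both commute with $D\alpha$. So $\operatorname{tr}(\Pi_c\Pi_j)$ is a continuous invariant function, and it is constant by transitivity.

For $x\in\{p,q\}$ we have $\varphi_x^{-1}(tc)=t\cP_x^{-1}c+O(1)$. Thus $\beta(tc)$ multiplies lengths in $F_j(x)$ by $\asymp\exp(t\lambda_x^j(\cP_x^{-1}c))$, for all $t\in\R$. The exponent is nonzero because $c$ is Anosov. If it is positive, then $F_j(x)$ is unstable and the trace is $\dim F_j$. If it is negative, the trace is $0$. So $\lambda_p^j\circ\cP_p^{-1}$ and $\lambda_q^j\circ\cP_q^{-1}$ have the same sign at $c$.

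If Anosov elements of $\beta$ are dense, these two functionals are positively proportional for every $j$. The bases $(\lambda_p^j\circ\cP_p^{-1})_j$ and $(\lambda_q^j\circ\cP_q^{-1})_j$ then have the same orientation. This forces $\det\cP_p\det\cP_q<0$, contrary to Lemma~\ref{lem:period}.
\end{proof}

\section{Twisted products}\label{sec:twist}

\subsection{The construction}\label{sec:data}

Lie algebras are denoted by gothic letters. We start from the following data.
\begin{enumerate}
\item[(D1)] A semisimple Lie group $L$, a closed cocompact subgroup $P$, and an abelian subgroup $T_L=A_L\times K_L$ of $P$, with $A_L\cong\R^r$ and $K_L$ compact. The group $\Ad(A_L)$ is diagonalizable over $\R$ on $\mathfrak l$, with zero weight space $\mathfrak t_L$.
\item[(D2)] An abelian group $T_H=H\times K_H$, with $H\cong\R^{k-r}$ and $K_H$ compact, and a Lie group $G$ containing $P\times T_H$ as a closed subgroup. The group $\Ad(H)$ is diagonalizable over $\R$ on $\fg$, with zero weight space $\mathfrak p\oplus\mathfrak t_H$.
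\item[(D3)] A torsion free cocompact lattice $\Lambda<G$.
\end{enumerate}
Put $T=T_L\times T_H$, $K=K_L\times K_H$ and $A=A_L\times H$. We identify $A$ with its Lie algebra $\R^k$. Define
\[
\widehat M=(L\times G/\Lambda)/P,\qquad [gp,x]=[g,px]\quad(p\in P).
\]
This is a bundle over $L/P$ with fiber $G/\Lambda$, so it is a closed real-analytic manifold. The group $L\times T_H$ acts on it by $(g',t)[g,x]=[g'g,tx]$. In terms of a local section of $L\to L/P$, the action reads $(z,x)\mapsto(g'z,c(g',z)tx)$, where $c$ is a $P$-valued cocycle over $L/P$.

The element $(g',t)$ fixes $[g,x]$ exactly when $p=g^{-1}g'g$ lies in $P$ and $ptx=x$. Stabilizers are therefore discrete and torsion free. In particular $K$ acts freely, and $A$ induces a locally free real-analytic action
\[
\alpha_0\colon\R^k\curvearrowright M=K\backslash\widehat M.
\]
The manifold $M$ will be connected in all our examples.

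\begin{proposition}\label{prop:anosov}
There is a real-analytic invariant splitting
\[
TM=T\cO\oplus\bigoplus_\gamma E_\gamma\oplus\bigoplus_\eta E_\eta,
\]
where $\gamma$ runs over the nonzero weights of $A_L$ on $\mathfrak l$ and $\eta$ over the nonzero weights of $H$ on $\fg$. For a suitable metric and a constant $C_0$, the element $(s,h)\in A_L\times H$ multiplies lengths in $E_\gamma$ by $e^{\gamma(s)}$, and lengths in $E_\eta$ by factors between $e^{\eta(h)-C_0|s|}$ and $e^{\eta(h)+C_0|s|}$. Consequently $(s,h)$ is Anosov whenever
\begin{equation}\label{eq:cone}
\gamma(s)\neq0\ \text{ for all }\gamma\qquad\text{and}\qquad|\eta(h)|>C_0|s|\ \text{ for all }\eta,
\end{equation}
and $\alpha_0$ is an Anosov action.
\end{proposition}

\begin{proof}
Identify the tangent spaces of $G/\Lambda$ with $\fg$ through the left action. By (D2), a tangent space of $L\times G/\Lambda$ is
\[
T_gL\oplus\mathfrak p\oplus\mathfrak t_H\oplus\bigoplus_\eta\fg_\eta .
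\]
The tangent space of the $P$-orbit is the graph of a linear map $\mathfrak p\to T_gL$. So $T_gL\oplus\mathfrak t_H\oplus\bigoplus_\eta\fg_\eta$ projects isomorphically onto the tangent space of $\widehat M$.

The image of $T_gL\oplus\mathfrak t_H$ is the tangent space of the $(L\times T_H)$-orbit. The generating vector fields identify it with $\mathfrak l\oplus\mathfrak t_H$, on which $T$ acts by the adjoint representation. By (D1), it is the sum of the tangent space of the $T$-orbit and of weight bundles $E_\gamma$ with the stated growth.

Since $P\times T_H$ commutes with $H$, it preserves $\fg_\eta$. Hence the image $E_\eta$ of $\fg_\eta$ is a well defined $(L\times T_H)$-invariant bundle. It is the pullback of the homogeneous vector bundle $L\times_P\fg_\eta$ over $L/P$. Choose a $K$-invariant metric on the latter. Then $h\in H$ multiplies lengths by exactly $e^{\eta(h)}$. As $L/P$ is compact, $s\in A_L$ changes lengths by factors between $e^{-C_0|s|}$ and $e^{C_0|s|}$.

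All these bundles are $K$-invariant, so they descend to $M$. To satisfy \eqref{eq:cone}, choose a generic $h$ and then a small generic $s$.
\end{proof}

\subsection{Twisting over projective lines}\label{sec:lines}

Let $\F$ be $\R$ or $\CC$, and let $L=\PGL_2(\F)^r$ act on $(\F\cup\{\infty\})^r$ by M\"obius maps. Take for $P$ the stabilizer of $(\infty,\dots,\infty)$, which is the affine group $(\F^*\ltimes\F)^r$, and let $T_L=(\F^*)^r$. Then (D1) holds, with $A_L$ the positive dilations and $K_L$ the dilations of modulus one.

Write $(z_1,\dots,z_r)$ for the projection $\widehat M\to L/P$. The functions $|z_j|$ descend to maps $M\to[0,\infty]$, and $\alpha_0(s,h)$ multiplies $|z_j|$ by $e^{s_j}$. Let $W<L$ be the group of order $2^r$ generated by the inversions $z_j\mapsto-1/z_j$. It acts on $A$ by changing the signs of the $s_j$. Put
\[
\Sigma=K\backslash G/\Lambda .
\]
For $w\in W$, the \emph{corner} $\Sigma_w\subset M$ is the image of $\{[w,x]:x\in G/\Lambda\}$.

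\begin{lemma}\label{lem:structure}
The action $\alpha_0$ has the following properties.
\begin{enumerate}
\item Each corner $\Sigma_w$ is an invariant copy of $\Sigma$, on which $\alpha_0(b)$ is left translation by $w(b)$.
\item Every invariant probability measure, and hence every periodic orbit, is supported on the union of the corners.
\item If $T_H$ is ergodic on $G/\Lambda$, then $\alpha_0$ is transitive.
\item The points $[n,x]$, with $n$ lower triangular unipotent, project to an open dense set $\Omega\subset M$. If $a=(s,h)$ with all $s_j>0$, then $[n,x]$ and $[e,x]$ are asymptotic under $ta$ as $t\to+\infty$.
\item $M$ is a fiber bundle over $\Sigma$, with fiber $(S^1)^r$ if $\F=\R$ and $(S^2)^r$ if $\F=\CC$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $t\in T_L$ we have $[tw,x]=[w,(w^{-1}tw)x]$, which gives (1). A probability measure on $[0,\infty]$ invariant under dilations is carried by $\{0,\infty\}$, which gives (2).

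Choose $g_0\in L$ sending $(\infty,\dots,\infty)$ to $(1,\dots,1)$. The map $(t,x)\mapsto[tg_0,x]$ identifies $T_L\times G/\Lambda$ with the open dense set where all $z_j\neq0,\infty$. There $T_L\times T_H$ acts by the product action, which gives (3).

The points $[n,x]$ are those where all $z_j\neq0$. For $t\in T_L$ we have $[tn,x]=[tnt^{-1},tx]$, and expanding dilations contract $n$ under conjugation. This gives (4).

Finally, let $Q$ be $\mathrm{PO}(2)^r$ or $\mathrm{PU}(2)^r$. Then $L=QP$ and $Q\cap P=K_L$, so $\widehat M=(Q\times G/\Lambda)/K_L$. As $K$ acts freely on $G/\Lambda$, the map $[q,x]\mapsto Kx$ induces a fibration $M\to\Sigma$ with fiber $K_L\backslash Q$. This gives (5).
\end{proof}

\subsection{Two families of data}\label{sec:families}

\subsubsection*{Family I}
Let $\F=\CC$, $r=2$, $n\geq4$ and $k=2n-2$. Let $V$ be the space of complex $n\times n$ matrices, with matrix units $E_{ij}$, and let
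\[
G=(\SL_n(\CC)\times\SL_n(\CC))\ltimes V,\qquad (g,g')\cdot v=gvg'^{-1}.
\]
Let $\mathfrak o$ be an order in a central division algebra of degree $n$ over $\Q(i)$. It is a lattice in $V$, and its units of reduced norm one form a cocompact lattice in $\SL_n(\CC)$ \cite{BHC}. Choose a torsion free subgroup $\Gamma$ of finite index in that lattice. We let $\Lambda$ be any subgroup of finite index in $(\Gamma\times\Gamma)\ltimes\mathfrak o$.

Let $T$ be the group of pairs $(t,t')$ of diagonal matrices, and let $T_H$ be defined by $t_1=t_1'$ and $t_2=t_2'$. Embed $T_L=(\CC^*)^2$ in $T$ by
\[
(\zeta_1,\zeta_2)\mapsto\big(\operatorname{diag}(\zeta_1,\zeta_2,1,\dots,1,(\zeta_1\zeta_2)^{-1}),I\big).
\]
Then $T=T_L\times T_H$. The group $T_L\ltimes(\CC E_{11}\oplus\CC E_{22})$ is a copy of $P$ that commutes with $T_H$.

In logarithmic coordinates $(u,u')$ on $A$, the nonzero weights of $\fg$ are $u_i-u_j$ and $u_i'-u_j'$ for $i\neq j$, and $u_i-u_j'$ for all $i,j$. The subspace $H$ contains $\{u=u'\}$, on which only the weights $u_i-u_i'$ vanish. For $i\geq3$ these do not vanish on $H$, because $n\geq4$. So (D2) holds.

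\subsubsection*{Family II}
Let $\F=\R$, $r=1$ and $k\geq2$. Let $V=\R^{k+1}$ and
\[
G=T\ltimes V,\qquad T=\{t\in(\R^*)^{k+1}:|t_1\cdots t_{k+1}|=1\}.
\]
Let $\mathfrak o$ be the ring of integers of a totally real field of degree $k+1$, viewed as a lattice in $V$ through its real embeddings. Let $U\cong\Z^k$ be generated by a system of fundamental units, one of which is negative in the first embedding. By Dirichlet's unit theorem, $\Delta=\log|U|$ is a lattice in $A$, and $\Lambda=U\ltimes\mathfrak o$ satisfies (D3).

Let $T_H=\{t_1=1\}$. Choose any line $A_L\subset A$ not contained in $H$, and let $K_L$ be generated by $(-1,1,\dots,1)$. Then $t_1$ identifies $T_L=A_L\times K_L$ with $\R^*$. Together with the first coordinate axis of $V$, it generates a copy of $P$ that commutes with $T_H$. The other weights $\log t_j$, $j\geq2$, do not vanish on $H$, because $k\geq2$. So (D2) holds.

\medskip

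In both families $K\backslash G$ is connected and simply connected. Hence $M$ is connected, $\pi_1(\Sigma)=\Lambda$, and the finite covers of $\Sigma$ are the spaces $K\backslash G/\Lambda'$ with $\Lambda'$ of finite index in $\Lambda$. Moreover $\Ad(A)$ is diagonalizable on $\fg$ with zero weight space $\mathfrak t$. So $A$ acts on these spaces by volume preserving Anosov actions. They have periodic orbits, by the closing lemma \cite{KS,SV}.

For a subspace $B\subset A$, let $G_B$ be the group generated by the sets $\exp\fg^\chi$, where $\fg^\chi$ runs over the weight spaces of $A$ with $\chi|_B\neq0$. By Mautner's phenomenon, every $B$-invariant function in $L^2(G/\Lambda')$ is $G_B$-invariant. For this and the other standard facts on lattices used below, see \cite{Mo}.

\begin{lemma}\label{lem:ergodic}
Let $\Lambda'<\Lambda$ have finite index and let $B\subset A$ be a hyperplane.
\begin{enumerate}
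\item In both families, $A$ is ergodic on $K\backslash G/\Lambda'$, every orbit of $TG_B$ in $G/\Lambda'$ is dense, and $T_H$ is ergodic on $G/\Lambda$.
\item In Family I, $B$ is ergodic on $G/\Lambda'$ and $\operatorname{Hom}(\Lambda',\R)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider Family I. The Lie algebra of $G_B$ is an ideal, since the centralizer of $B$ normalizes it. As $B$ projects nontrivially to both copies of $\SL_n(\CC)$, this ideal meets both copies of $\mathfrak{sl}_n(\CC)$. It therefore contains them, and also $V$. So $G_B=G$, and likewise $G_H=G$. This proves the assertions on ergodicity and density.

A homomorphism $\Lambda'\to\R$ restricts on $\Lambda'\cap V$ to a real linear functional that is invariant under the image of $\Lambda'$ in $\SL_n(\CC)^2$. This functional vanishes by Borel density. So the homomorphism factors through a lattice in $\SL_n(\CC)^2$, and it vanishes by property (T).

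In Family II, each of $G_B$ and $G_H$ contains a coordinate axis of $V$. A character of $V/(\Lambda'\cap V)$ is given by an element of the number field, and a nonzero element has no zero coordinate. Hence each axis acts minimally and ergodically on every torus fiber of $G/\Lambda'\to T/U'$, where $U'$ is the image of $\Lambda'$ in $U$. This gives the first two assertions. It also shows that $T_H$-invariant functions on $G/\Lambda$ descend to $T/U$. The first embedding maps $U$ onto a subgroup of $\R^*$ that has rank at least two and contains a negative number. Such a subgroup is dense, so $T_H$ is dense in $T/U$.
\end{proof}

\begin{proposition}\label{prop:nonalgebraic}
In both families, $\alpha_0$ is transitive and satisfies (3) and (4) of Theorem~\ref{thm:main}. Moreover, no $C^0$ time change of a finite cover of $\alpha_0$ preserves a probability measure of full support.
\end{proposition}

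\begin{proof}
Transitivity and (4) follow from Lemmas~\ref{lem:structure} and~\ref{lem:ergodic}.

In a flow box, an invariant measure of a time change is the product of a holonomy invariant transverse measure with Lebesgue measure in the new time. Using Lebesgue measure in the old time instead gives a finite $\alpha_0$-invariant measure with the same support. By Lemma~\ref{lem:structure}(2), this support lies over the corners. Since an algebraic action preserves Haar measure, this also proves the first half of (3).

For the second half we apply Lemma~\ref{lem:orientation}. We claim that there are linearly independent weights $\chi_1,\dots,\chi_k$ of $A$, none vanishing on $H$, such that each weight projection $\fg\to\fg^{\chi_j}$ commutes with $\Ad(P\times T_H)$. In Family II, take $\log t_2,\dots,\log t_{k+1}$. In Family I, take the root spaces of $\mathfrak{sl}_n(\CC)\oplus\mathfrak{sl}_n(\CC)$ spanned over $\CC$ by $(E_{in},0)$ and by $(0,E_{ni})$, for $i<n$. Let $v\in\CC E_{11}\oplus\CC E_{22}$. Then $E_{in}v=vE_{ni}=0$, so $\Ad(v)$ fixes these root spaces pointwise. Also $\Ad(v)-I$ takes values in $V$, which the projections kill. This proves the claim.

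As in the proof of Proposition~\ref{prop:anosov}, each $\fg^{\chi_j}$ defines an invariant subbundle $F_j$ of $\cN$ with an invariant complement. On $\Sigma_w$, the map $\alpha_0(b)$ multiplies lengths in $F_j$ by $\asymp e^{\chi_j(w(b))}$. Let $w$ be a single inversion, and choose periodic points $p\in\Sigma_e$ and $q\in\Sigma_w$. Since $w$ acts on $A$ as a reflection, the bases $(\chi_j)_j$ and $(\chi_j\circ w)_j$ are oppositely oriented.
\end{proof}

\section{Flow factors of time changes}\label{sec:factors}

In this section $\alpha_0$ comes from Family I or II and is lifted to a finite cover $M'$ of $M$. Let $\beta$ be a $C^0$ time change of the lift, with cocycle $\varphi$, and let $(f,\sigma,\pi)$ be a flow factor of $\beta$. With $\tau=\sigma\circ\varphi$ we have
\begin{equation}\label{eq:factor}
\pi(\alpha_0(b)x)=f^{\tau_x(b)}\pi(x),
\end{equation}
and every $\tau_x\colon\R^k\to\R$ is onto.

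Let $\Sigma'=K\backslash G/\Lambda'$ be a component of the preimage of $\Sigma_e$. By Lemmas~\ref{lem:period} and~\ref{lem:ergodic}, there is a linear functional $\lambda\neq0$ such that
\begin{equation}\label{eq:generic}
\tau_x(b)=\lambda(b)+o(|b|)\qquad\text{for Haar almost every }x\in\Sigma'.
\end{equation}
The next proof adapts the Katok--Spatzier device of moving along the kernel of one functional while contracting another direction.

\begin{proposition}\label{prop:corner}
Suppose that $f$ has no fixed point, or that the time change is $C^1$. Then $\pi(\Sigma')$ is a fixed point or a periodic orbit of $f$. In Family I it is a fixed point.
\end{proposition}

\begin{proof}
View $\pi$ and $\tau$ as $K$-invariant maps on $G/\Lambda'$, and write $b\cdot x$ for the left action of $A$. Let $B=\ker\lambda$, and let $\chi$ be a weight with $\chi|_B\neq0$. Choose $b\in B$ with $\chi(b)<0$, and $a$ with $\lambda(a)>0$.

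Let $x$ satisfy \eqref{eq:generic}. By the intermediate value theorem there are $t_n=o(n)$ such that $b_n=nb+t_na$ satisfies $\tau_x(b_n)=0$ for large $n$. Note that $b_n/n\to b$. Let $v\in\fg^\chi$, and put $x_\theta=\exp(\theta v)x$ for $\theta\in[0,1]$. Then
\[
b_n\cdot x_\theta=\exp(e^{\chi(b_n)}\theta v)(b_n\cdot x)\qquad\text{and}\qquad\pi(b_n\cdot x)=\pi(x).
\]
By \eqref{eq:factor} and the uniform continuity of $\pi$,
\begin{equation}\label{eq:limit}
f^{\tau_{x_\theta}(b_n)}\pi(x_\theta)\longrightarrow\pi(x)\qquad\text{uniformly in }\theta.
\end{equation}

We claim that, for all sufficiently small $v$, we have $\limsup_n|\tau_{x_1}(b_n)|\leq C_1$. Here neither $C_1$ nor the required smallness depends on $x$.

Suppose first that the time change is $C^1$. Cut $b_n$ into $n$ equal steps. These steps are bounded, and after $i$ of them the images of $x$ and $x_1$ are at distance $O(e^{i\chi(b)/2})$, once $n$ is large. Since $\tau$ is Lipschitz for bounded times, $|\tau_{x_1}(b_n)-\tau_x(b_n)|$ is at most the sum of a fixed geometric series.

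Suppose instead that $f$ has no fixed point. By compactness its periods are bounded below. So there are $C_1,\varepsilon>0$ with $d(f^{\pm C_1}y,y)>2\varepsilon$ for all $y\in Y$. Take $v$ so small that $d(\pi(x_\theta),\pi(x))<\varepsilon$ for all $x$ and $\theta$. By \eqref{eq:limit}, for large $n$ the continuous function $\theta\mapsto\tau_{x_\theta}(b_n)$ omits the values $\pm C_1$. It vanishes at $\theta=0$, so the claim follows.

Passing to a subsequence in \eqref{eq:limit}, we obtain
\[
\pi(x)\in f^{[-C_1,C_1]}\pi(\exp(v)x).
\]
This is a closed condition on $x$, so it holds for all $x$. Small elements $\exp v$ of this kind generate $G_B$. Hence $\pi$ maps each orbit of $TG_B$ into a single orbit of $f$.

Let $p\in G/\Lambda'$ project to a periodic point of $\Sigma'$. The functional $\sigma\circ\cP_p$ is nonzero on the stabilizer of that point, so the $f$-orbit of $\pi(p)$ is a fixed point or a circle. It contains the image of $TG_Bp$, which is dense by Lemma~\ref{lem:ergodic}. So it equals $\pi(\Sigma')$.

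Suppose that this orbit is a circle, and parametrize it by the time of $f$. In Family I we have $H^1(\Sigma';\R)=0$, so $\pi|_{\Sigma'}$ lifts to a continuous map $u\colon\Sigma'\to\R$. By \eqref{eq:factor} and continuity in $b$, we get $\tau_x(b)=u(b\cdot x)-u(x)$. This is bounded, whereas $\tau_x$ is onto $\R$.
\end{proof}

\begin{proposition}\label{prop:dimension}
If the time change is $C^1$ and the flow factor is smooth, then $\dim Y\leq1$.
\end{proposition}

\begin{proof}
Choose $a=(s,h)$ with all $s_j>0$, such that $\lambda(a)\neq0$ for the functional $\lambda$ of each of the finitely many components $\Sigma'$. Let $\Omega'\subset M'$ be the preimage of $\Omega$. By Lemma~\ref{lem:structure}(4), each $x\in\Omega'$ is forward asymptotic under $\alpha_0(ta)$ to a point of some $\Sigma'$. For a dense set of $x$ this point satisfies \eqref{eq:generic}, and then $\tau_x(ta)/t\to\lambda(a)$. Therefore the $G_\delta$ set
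\[
Z=\{x\in\Omega':\sup_{t\geq0}|\tau_x(ta)|=\infty\}
\]
is dense in $M'$.

Let $x\in Z$, and suppose that $\tau_x(ta)$ is unbounded above. For $\theta\geq0$, let $t(\theta)$ be the first $t\geq0$ with $\tau_x(ta)=\theta$. Then $t(\theta)\to\infty$, so $f^\theta\pi(x)=\pi(\alpha_0(t(\theta)a)x)$ approaches $\pi(\Sigma')$ as $\theta\to+\infty$. If $\tau_x(ta)$ is unbounded below, the same holds as $\theta\to-\infty$. By Proposition~\ref{prop:corner}, for every $x\in Z$ one of the two limit sets of $\pi(x)$ is a fixed point or a periodic orbit.

Assume that $\dim Y\geq2$. Since $\alpha_0$ is transitive on $M$, finitely many orbits have dense union in $M'$. One of them is dense in a nonempty open invariant set. The image $Y'$ of that set is open and $f$-invariant, and it contains an orbit dense in $Y'$.

Let $O_1,O_2\subset Y'$ be nonempty and open. Then $O=f^{\theta_0}O_1\cap O_2$ is nonempty for some $\theta_0\in\R$. Compact orbit arcs are nowhere dense in $Y$, so the dense orbit visits $O$ at an unbounded set of times. Hence $f^\theta O\cap O\neq\emptyset$ for arbitrarily large $\theta>0$, and so $f^\theta O_1\cap O_2\neq\emptyset$ for arbitrarily large $\theta>0$. By Baire's theorem, for a residual set of points of $Y'$, both limit sets contain $Y'$. As $\pi$ is open, the preimage of this set is residual in $\pi^{-1}(Y')$. It therefore meets $Z$, a contradiction.
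\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Let $\alpha_0$ come from Family I with $2n-2=k$. For $j=1,2$, consider the real-analytic function
\[
\rho_j=\frac{|z_j|^2-1}{|z_j|^2+1}=\tanh\log|z_j|\colon M\to[-1,1].
\]
Let $e_1,e_2$ be the standard basis of $A_L$. Following \cite{V,MS}, we reparametrize each of these two directions by a cocycle over the other:
\[
\varphi_x(s_1,s_2,h)=\Big(s_1+\delta\!\int_0^{s_2}\!\rho_2(\alpha_0(te_2)x)\,dt,\ \ s_2+\delta\!\int_0^{s_1}\!\rho_1(\alpha_0(te_1)x)\,dt,\ \ h\Big).
\]
This is a cocycle, because $\rho_j$ is invariant under the hyperplane $s_j=0$. It satisfies $\|D_b\varphi_x-I\|\leq\delta$. For $0<\delta<1$ each $\varphi_x$ is therefore a diffeomorphism, and $\varphi$ defines a real-analytic time change $\alpha$. We fix $\delta$ so small that $\alpha$ is Anosov, using Lemma~\ref{lem:persist}.

By Lemma~\ref{lem:structure}(5), $\pi_1(M)=\pi_1(\Sigma)=\Lambda$. So the finite covers of $\alpha$ are given by the same construction, with subgroups of finite index in $\Lambda$. These belong to Family I as well, and it suffices to prove (1)--(4) on $M$.

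The actions $\alpha$ and $\alpha_0$ have the same orbits and the same time changes. Hence transitivity, (3) and (4) follow from Proposition~\ref{prop:nonalgebraic}.

\subsubsection*{Proof of (2)}
By Proposition~\ref{prop:corner}, a nonsingular flow factor of a $C^0$ time change would have a fixed point, which is absurd. By Proposition~\ref{prop:dimension}, a nontrivial smooth flow factor of a $C^1$ time change would be a submersion $M\to S^1$. But $H^1(M;\R)=0$ by Lemma~\ref{lem:ergodic}(2). So this map would lift to a real function on $M$, which has a critical point.

\subsubsection*{Proof of (1)}
Let $(f,\sigma,\pi)$ be a flow factor of $\alpha$, so that $\pi$ is invariant under $\alpha(\ker\sigma)$. On a corner, $\rho_1$ and $\rho_2$ are constant, so $\varphi_x$ is a fixed linear map. Thus $\ker\sigma$ acts on each corner as a hyperplane of $A$. By Lemma~\ref{lem:ergodic}(2), $\pi$ is constant on each corner.

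Let $M^*$ be the open dense set where $\xi=(\log|z_1|,\log|z_2|)$ is finite, and put
\[
\Phi(\xi)=(\xi_1+\delta\log\cosh\xi_2,\ \xi_2+\delta\log\cosh\xi_1).
\]
For $x\in M^*$, the definition of $\varphi$ reads $\varphi_x(s,h)=(\Phi(\xi(x)+s)-\Phi(\xi(x)),h)$. Hence
\[
\Phi\big(\xi(\alpha(v,h)x)\big)=\Phi(\xi(x))+v\qquad\text{for }(v,h)\in\R^2\times H.
\]
The map $\Phi$ is at bounded distance from $\Phi_0(\xi)=(\xi_1+\delta|\xi_2|,\ \xi_2+\delta|\xi_1|)$, which is a positively homogeneous bi-Lipschitz homeomorphism of $\R^2$. It follows that
\begin{equation}\label{eq:escape}
\xi(\alpha(tv,th)x)=t\,\Phi_0^{-1}(v)+O(1)\qquad\text{as }t\to+\infty.
\end{equation}
For $v\neq0$, the vector $\Phi_0^{-1}(v)$ has a zero coordinate only if $v$ lies on one of the four rays through $(\pm1,\delta)$ and $(\delta,\pm1)$. No two of these rays are opposite, since $0<\delta<1$.

As $H$ has codimension two, $\ker\sigma$ contains an element $(v,h)$ with $v\neq0$. After changing its sign if necessary, both coordinates of $\Phi_0^{-1}(v)$ are nonzero. By \eqref{eq:escape}, all points of $M^*$ then approach one and the same corner under $\alpha(tv,th)$. So on $M^*$ the map $\pi$ equals its value on that corner, and $Y$ is a point. This completes the proof of Theorem~\ref{thm:main}.\qed

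\begin{proof}[Proof of Corollary~\ref{cor:open}]
By the structural stability of Anosov actions \cite[Theorem 7.1]{HPS}, an action $C^1$ close to $\alpha$ is Anosov and orbit equivalent to $\alpha$. Transitivity and the first halves of (2) and (3), on all finite covers, depend only on the orbit equivalence class.
\end{proof}

\section{Applications to Cartan actions and semisimple groups}\label{sec:applications}

\subsection{Proof of Theorem~\ref{thm:cartan}}

We use Family II. Call a subspace of $A$ \emph{rational} if it is spanned by elements of $\Delta$, and fix a rational subspace $R$ of dimension $m$. We have $H\cap\Delta=0$, since a unit of absolute value one in a real embedding is $\pm1$. So $R\not\subset H$. Choose the line $A_L\subset R$ outside $H$ and outside every proper rational subspace of $R$.

The splitting of Proposition~\ref{prop:anosov} consists of line bundles: two with weights $\pm s$, and $k$ whose weights are the coordinates on
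\[
H=\{(0,h_2,\dots,h_{k+1}):h_2+\dots+h_{k+1}=0\}.
\]
Given any two of them, some element satisfying \eqref{eq:cone} expands one and contracts the other. So $\alpha_0$ is Cartan, with real-analytic coarse Lyapunov bundles. Propositions~\ref{prop:nonalgebraic} and~\ref{prop:dimension} show that it is transitive and has the properties claimed for the suspension.

Let $J=R+\Delta\cong\R^m\times\Z^l$. The homomorphism $G\to A/J$, $(t,v)\mapsto\log|t|$, kills $\Lambda$, $P$ and $K$. Applied to the second entry of $[g,x]$, it gives a fibration
\[
\Theta\colon M\to A/J,\qquad\Theta(\alpha_0(b)x)=\Theta(x)+b.
\]
Thus $\alpha_0$ is the suspension of the action of $J$ on $M_0=\Theta^{-1}(0)$. By Lemma~\ref{lem:structure}(5), $M_0$ is a circle bundle over a $\mathbb T^{k+1}$-bundle over $\mathbb T^m$. So it is connected, of dimension $k+m+2$. The action of $J$ is transitive because $\alpha_0$ is, and it is Cartan because $J$ meets every open cone. An algebraic finite cover would give, after suspension, an invariant measure of full support on a finite cover of $M$. Proposition~\ref{prop:nonalgebraic} excludes this.

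Suppose that a subgroup $J'<J$ of finite index, acting on a finite cover of $M_0$, has a $C^1$ rank one factor on $Y$ with homomorphism $\sigma$. Its suspension is a finite cover $M'$ of $M$. Extend $\sigma$ linearly to $A$. If the factor is a diffeomorphism, its suspension is a smooth flow factor of $M'$ of dimension at least two, contrary to Proposition~\ref{prop:dimension}.

So the factor is a flow without fixed points, and $\sigma(J')=\R$. It extends to a smooth flow factor of $M'$, and $Y$ is a circle by the same proposition. After rescaling $\sigma$, we get a continuous map
\[
\pi\colon M'\to\R/\Z,\qquad\pi(\alpha_0(b)x)=\pi(x)+\sigma(b).
\]
Such a map takes equal values at asymptotic points. The universal cover of $\mathrm{PSL}_2(\R)$ acts on a further finite cover of $M'$, namely any that also covers a component of $\widehat M$. There $\pi$ is invariant under the upper and lower unipotent subgroups, since these are contracted by elements of $A_L$. They generate the whole group, so $\sigma(A_L)=0$.

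On the other hand, the point $K\Lambda\in\Sigma_e$ has stabilizer $\Delta$. So $\sigma$ takes integer values on a subgroup of finite index in $\Delta$, and $\ker\sigma$ is rational. By the choice of $A_L$, it contains $R$. Then $\sigma(J')$ is countable, a contradiction.\qed

\subsection{Proof of Theorem~\ref{thm:semisimple}}

Let $V_{p,q}$ be the space of real polynomials that are homogeneous of degree $p$ in $x_1,\dots,x_7$ and of degree $q$ in $y_1,\dots,y_7$. It is the irreducible representation $\operatorname{Sym}^p\R^7\otimes\operatorname{Sym}^q\R^7$ of $\SL_7(\R)^2$. Make
\[
\mathfrak n=V_{1,2}\oplus V_{4,1}\oplus V_{5,3}
\]
a two-step nilpotent Lie algebra by setting $[v,v']=-[v',v]=vv'$ for $v\in V_{1,2}$ and $v'\in V_{4,1}$, with all other brackets of summands zero. Let $N$ be the corresponding simply connected group, and let $G=\SL_7(\R)^2\ltimes N$.

\begin{lemma}\label{lem:lattice}
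The group $G$ has a torsion free cocompact lattice.
\end{lemma}

\begin{proof}
Let $D_1$ be a central division algebra of degree $7$ over $\Q$. Its Brauer class has order $7$. Let $D_2$ be the division algebra in the class $3[D_1]$, which also has degree $7$. Both split over $\R$, as their degree is odd. So $\mathbf S=\SL_1(D_1)\times\SL_1(D_2)$ is an anisotropic $\Q$-form of $\SL_7(\R)^2$.

We check that the three representations are defined over $\Q$, which is a special case of Tits' criterion \cite{Ti}. For each of the pairs $(1,2)$, $(4,1)$ and $(5,3)$, the number $p+3q$ is divisible by $7$. Hence $D_1^{\otimes p}\otimes D_2^{\otimes q}$ is a matrix algebra over $\Q$. Its simple module is a rational representation of $\mathbf S$, which becomes $(\R^7)^{\otimes p}\otimes(\R^7)^{\otimes q}$ over $\R$. In it, $V_{p,q}$ is the eigenspace of the Casimir operator for the largest eigenvalue. The operator and the eigenvalue are rational, so $V_{p,q}$ is defined over $\Q$.

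The space of equivariant maps $V_{1,2}\otimes V_{4,1}\to V_{5,3}$ is one dimensional and defined over $\Q$. After rescaling the rational structure of $V_{5,3}$, the bracket is therefore rational. Thus $G$ is the group of real points of a $\Q$-group whose quotient by its unipotent radical is anisotropic. Arithmetic subgroups of such a group are cocompact lattices \cite{BHC}, and they have torsion free subgroups of finite index.
\end{proof}

Let $S\cong\SL_6(\R)^2$ be the subgroup that fixes $x_1,y_1$ and acts on the remaining variables. Let $H$ be its group of positive diagonal matrices. Let $C\cong\R^2$ be the positive diagonal subgroup of $\SL_7(\R)^2$ that centralizes $S$, parametrized so that $(c_1,c_2)$ multiplies $x_1$ by $e^{c_1}$ and $y_1$ by $e^{c_2}$. The monomials
\[
x_1y_1^2,\qquad x_1^4y_1,\qquad x_1^5y_1^3
\]
span the Lie algebra of a Heisenberg group $N_0<N$. The group $C$ acts on the first two with the independent weights $c_1+2c_2$ and $4c_1+c_2$, and on the third with their sum. Hence $CN_0$ is isomorphic to the group $P$ of upper triangular matrices with positive diagonal in $L=\SL_3(\R)$, with $C$ corresponding to the diagonal subgroup $A_L$. It commutes with $S$ and meets it trivially.

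Take $K_L$ and $K_H$ trivial, so that (D1) holds. No root of $\mathfrak{sl}_7\oplus\mathfrak{sl}_7$ vanishes on $H$. A monomial has weight zero for $H$ only if $x_2,\dots,x_7$ have equal exponents and $y_2,\dots,y_7$ have equal exponents. Since $p,q\leq5$, all these exponents are then zero. So the zero weight space of $H$ in $\fg$ is $\mathfrak h\oplus\mathfrak c\oplus\mathfrak n_0$, which is (D2). Lemma~\ref{lem:lattice} gives (D3).

The manifold $M=\widehat M$ is diffeomorphic to $\mathrm{SO}(3)\times G/\Lambda$. The formula $(g',t)[g,x]=[g'g,tx]$ defines an action of $L\times S$ on it, which is locally free by the computation of stabilizers in \S\ref{sec:data}. Its restriction to the split Cartan subgroup $A_L\times H$ is Anosov by Proposition~\ref{prop:anosov}.

The ideal generated by the nonzero weight spaces of $H$ contains both copies of $\mathfrak{sl}_7$, and hence also $\mathfrak n$. By Mautner's phenomenon, $S$ is ergodic on $G/\Lambda$. As $L$ is transitive on $L/P$, the action has a dense orbit. An invariant probability measure on $M$, or on a finite cover, would project to an $\SL_3(\R)$-invariant probability measure on the projective plane. There is none.\qed

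\subsection{Proof of Theorem~\ref{thm:volume}}

Let two multiplicatively independent units of a totally real cubic field act on $\mathbb T^3=\R^3/\mathfrak o$. Write $(b,x)\mapsto b\cdot x$ for the suspended $\R^2$-action on a $5$-manifold $\Sigma$, and $(\Theta_1,\Theta_2)\colon\Sigma\to\R^2/\Z^2$ for the equivariant projection. The three coordinate axes give invariant line bundles with weights $\chi_1,\chi_2,\chi_3$. Any two of these weights are independent, and none vanishes at $(0,1)$.

Let $g^s$ be the geodesic flow on the unit tangent bundle $X$ of a closed hyperbolic surface. Let $\vartheta\colon X\to\R/\Z$ be pulled back from a smooth homotopically nontrivial map on the surface. Let $c_y(s)$ be the real valued cocycle that lifts $\vartheta(g^sy)-\vartheta(y)$. Define
\begin{gather*}
M=\{(y,x)\in X\times\Sigma:\vartheta(y)=\Theta_1(x)\},\\
\alpha(s,t)(y,x)=\big(g^sy,\,(c_y(s),t)\cdot x\big).
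\end{gather*}
Then $M$ is a flat $\mathbb T^3$-bundle over $X\times S^1$, and $\alpha$ is the horizontal lift of the product action. It preserves volume. It is ergodic, because $\alpha(0,t)$ is ergodic on each fiber of $M\to X$ and $g^s$ is ergodic on $X$.

The bundle $TM$ is the invariant sum of $T\cO$, the horizontal lifts of the stable and unstable bundles of $g^s$, and three vertical line bundles $F_j$. On $F_j$, the map $\alpha(s,t)$ multiplies lengths by $e^{\chi_j(c_y(s),t)}$. Since $c_y(s)=O(|s|)$, the element $(\varepsilon,1)$ is Anosov for small $\varepsilon>0$.

Choose a closed geodesic along which $c_y(s)/s$ tends to some $\bar c\neq0$. For the reversed geodesic the limit is $-\bar c$. The points of the zero section over these two geodesics are periodic. At them, $F_1$ and $F_2$ have the functionals $(s,t)\mapsto\chi_j(\pm\bar cs,t)$, $j=1,2$. These are oppositely oriented bases, and Lemma~\ref{lem:orientation} applies.\qed

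\end{document}
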